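\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{mainresult}{Theorem}
\renewcommand{\themainresult}{\Alph{mainresult}}
\theoremstyle{remark}
\newtheorem*{idea}{Idea of the proof}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\cM}{\mathcal M}\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}\newcommand{\cO}{\mathcal O}
\newcommand{\tY}{\widetilde Y}\newcommand{\hY}{\widehat Y}
\newcommand{\tG}{\widetilde G}\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\wt}{wt}
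\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Conf}{Conf}
\setlist[enumerate]{label=\textup{(\roman*)}}

\begin{document}
\title[Fock--Goncharov duality for closed surfaces]{Fock--Goncharov duality for character varieties of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14M35, 13F60; Secondary 14J33, 14E30, 57K20}
\keywords{Character varieties, Langlands duality, tropical points, log Calabi--Yau varieties, valuative independence}

\begin{abstract}
Mirror symmetry predicts that the regular functions on a character variety have a basis indexed by the integral tropical points of the character variety of the Langlands dual group. For punctured surfaces this is the duality conjecture of Fock and Goncharov, which has been established by cluster methods. We prove the prediction for every closed surface of genus at least two and every simply connected simple group. The tropical points are defined by the poles of the Goldman volume form. The basis is valuatively independent, and its parametrization is equivariant under the mapping class group. In coordinates obtained by cutting the surface along a curve, the leading exponent of a basis element is a coordinate vector of its index.

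Cutting gives Weyl group covers of the two character varieties which are birational to dual tori. We determine the top terms of all regular functions along the twist flow. We then compare two curves by spinning a triangulation around one of them. The same comparison matches the two Weyl group actions on the walls of the chamber.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{Character varieties and their tropical points}
Let $S$ be a closed oriented surface of genus $g\ge2$. Let $G$ be a simply connected simple complex group of rank $r$, with maximal torus $T$, weight lattice $\Lambda$ and Weyl group $W$. Let $H$ be the Langlands dual group. It is adjoint, and $\Lambda$ is the cocharacter lattice of its maximal torus $T_H$. Put
\[
 \cM_G=\Hom(\pi_1S,G)/\!\!/G,
\]
and let $\cM_H$ be the component of $\Hom(\pi_1S,H)/\!\!/H$ containing the trivial representation. Both varieties carry the volume form $\Omega$ given by the top power of Goldman's symplectic form.

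A \emph{degree function} on a variety is the negative of a real valuation of its function field, trivial on $\C$. For $\cM=\cM_G$ or $\cM_H$, the set of \emph{integral tropical points} is
\begin{equation}\label{eq:trop}
 \cM(\Z^t)=\{-n\ord_E:\ n\in\Z_{\ge0},\ \ord_E(\Omega)=-1\},
\end{equation}
where $E$ runs over the prime divisors on normal birational models of $\cM$. The mapping class group acts on this set. A basis $(\theta_i)$ of $\C[\cM_G]$ is \emph{valuatively independent} if
\[
 v\Bigl(\sum_ia_i\theta_i\Bigr)=\max\{v(\theta_i):a_i\ne0\}\qquad\text{for all }v\in\cM_G(\Z^t).
\]

\subsection{History and motivation}
For $G=\mathrm{SL}_2$, the trace functions of multicurves form a basis of $\C[\cM_G]$ \cite{PS}. Multicurves also define valuations, through intersection numbers; see \cite{MS}. Thus the same objects index functions and points at infinity. Fock and Goncharov conjectured that this persists for every group on surfaces with punctures or boundary, provided that one side is replaced by the Langlands dual \cite{FG06,FG09}. They also asked that the highest exponent of each basis element be the coordinate vector of its index.

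For such surfaces, Goncharov and Shen first constructed bases depending on a triangulation \cite{GS15}. They then proved the equivariant statement, apart from a few exceptional surfaces \cite{GS18,GS19}, using the theta functions of Gross, Hacking, Keel and Kontsevich \cite{GHKK} and a theorem of Shen \cite{Shen}. For the web approach to $\mathrm{SL}_3$ see \cite{DS}. All these results start from an ideal triangulation, which a closed surface does not have.

Mirror symmetry predicts the duality for closed surfaces as well. Functions on an affine log Calabi--Yau variety with maximal boundary should have a basis indexed by the tropical points of its mirror \cite{GHK}, and Langlands dual character varieties should be mirror to each other \cite{HT}. Several ingredients have appeared recently. Arg\"uz and Bousseau constructed log Calabi--Yau compactifications for $\mathrm{SL}_2$ \cite{AB}. Su constructed them for generic relative character varieties of all reductive groups, by a Poisson criterion which we use below \cite{Su}. Blum and Liu proved that affine log Calabi--Yau varieties have valuatively independent bases \cite{BL}, following the cluster case \cite{CMMM}; their theorem does not describe the index set. Sun and Wang gave coordinates on the $\mathrm{SL}_3$ web basis of a closed surface \cite{SW}. To our knowledge, an equivariant identification with tropical points of the dual character variety of a closed surface was available only in rank one.

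\subsection{Main results}

\begin{mainresult}[Section~\ref{sec:proof}]\label{thm:A}
Valuatively independent bases of $\C[\cM_G]$ exist, and each of them is in canonical bijection with $\cM_H(\Z^t)$. Write $\theta_p$ for the element corresponding to $p$.
\begin{enumerate}
\item The pairing $\cM_H(\Z^t)\times\cM_G(\Z^t)\to\Z$, $(p,v)\mapsto v(\theta_p)$, is independent of the basis and invariant under the mapping class group. It determines $p$.
\item The basis can be chosen so that $\varphi\cdot\theta_p\in\C^*\theta_{\varphi\cdot p}$ for every mapping class $\varphi$.
\end{enumerate}
\end{mainresult}

The bijection is characterized by highest terms. Let $\gamma$ be an oriented nonseparating simple closed curve. Choosing a flag fixed by the monodromy along $\gamma$ defines $W$-covers of $\cM_G$ and $\cM_H$. A triangulation of $S\setminus\gamma$, with some auxiliary data, is called a \emph{chart} $c$. It determines a lattice $L_c$. The cover of $\cM_G$ is birational to the torus with character lattice $L_c$, and the cover of $\cM_H$ to the torus with cocharacter lattice $L_c$. Charts and their monomial \emph{orders} are defined in Section~\ref{sec:charts}.

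The torus $T$ acts on the first cover by regluing along $\gamma$, and we call its weights \emph{twist weights}. For $p\in\cM_H(\Z^t)$, the degrees of the eigenvalues of the monodromy along $\gamma^{-1}$ form a $W$-orbit in $\Lambda$. Its dominant element is the \emph{length} $\ell_\gamma(p)$.

\begin{mainresult}[Section~\ref{sec:proof}]\label{thm:B}
Let $\gamma$ be as above and let $c$ be a chart for $\gamma$.
\begin{enumerate}
\item Restriction of monomial degree functions gives a bijection $L_c/W\simeq\cM_H(\Z^t)$, where $W$ acts piecewise linearly.
\item For every order on $c$, the leading exponent of $\theta_p$ lies in the orbit corresponding to $p$.
\item The convex hull of the twist weights of $\theta_p$ is the convex hull of $W\ell_\gamma(p)$.
\item If $p$ is the point defined by regluing along $\gamma$ with a dominant cocharacter $\mu$ of $T_H$, then $\theta_p$ is a class function of the monodromy along $\gamma$, with highest weight $\mu$.
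\end{enumerate}
\end{mainresult}

Part (iii) extends to all ranks the fact that the degree of a multicurve along the twist flow of $\gamma$ is its intersection number with $\gamma$. We do not prove positivity of structure constants, and we do not compare the basis with theta functions defined by curve counts.

\subsection{The model calculation}
The answer is visible in genus one, where $\cM_G=(T\times T)/W$ and $\cM_H=(T_H\times T_H)/W$. Let $t$ and $s$ be the monodromies along $\gamma$ and along a dual curve. The orbit sums of the monomials $\kappa(t)\lambda(s)$ form a basis indexed by $(\Lambda\times\Lambda)/W$. The corresponding tropical point of $\cM_H$ gives degree $\lambda$ to $t^{-1}$ and degree $\kappa$ to $s$. This rule is Poincar\'e duality, so it is $\mathrm{SL}_2(\Z)$-equivariant. If monomials are compared first by $\lambda$, the leading exponents are the pairs with
\[
 \lambda\ \text{dominant},\qquad \langle\kappa,\alpha^\vee\rangle\ge0\ \text{ for each simple root $\alpha$ with }\langle\lambda,\alpha^\vee\rangle=0 .
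\]
In higher genus, the monomials are replaced by theta functions of the cut surface, and $\langle\kappa,\alpha^\vee\rangle$ by a piecewise linear function $k_\alpha$.

\subsection{Ideas of the proofs}
\emph{One curve.} The top twist component of a regular function is a section of a line bundle on the space of framed local systems on $S\setminus\gamma$ with matching eigenvalues. A vanishing theorem shows that every section with the necessary Weyl symmetry occurs. These sections have a basis of orbit sums of cluster theta functions. This determines all leading exponents. It also shows that the logarithmic form of the torus has no poles on $\cM_G$, so the results of Su and of Blum--Liu apply.

\emph{Two curves.} Let $\delta$ be disjoint from $\gamma$. Under powers of the Dehn twist along $\delta$, a chart for $\gamma$ converges to a chart for $\gamma\cup\delta$. The limiting change of exponents for $G$ equals the limiting change of tropical coordinates for $H$. Hence the tropical point attached to a basis element does not depend on the curve.

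\emph{The walls.} Bijectivity is immediate where $\ell_\gamma$ is regular. On a wall, one must compare the action of a reflection on theta functions with its action on tropical points. We compare them at points where $\ell_\delta$ is regular, and conclude by continuity.

\subsection{Organization and conventions}
Section~\ref{sec:background} states the results we use. Sections~\ref{sec:charts} and~\ref{sec:spin} construct and compare the charts. Section~\ref{sec:top} determines top terms, and Section~\ref{sec:volume} identifies the volume form and the tropical points. Section~\ref{sec:proof} proves both theorems.

We put $\lambda^*=-w_0\lambda$ and $t^*=w_0(t)^{-1}$, and write $W_\lambda$ for the stabilizer of $\lambda$. Torsors under tori are also called tori, and identities between monomials are understood up to nonzero constants. A real cocharacter $u$ defines the \emph{monomial degree function} $\sum_ma_mx^m\mapsto\max\{u(m):a_m\ne0\}$.

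\section{Background}\label{sec:background}

\subsection{Flags and cluster coordinates}
Let $B=TU$ and $B^-=TU^-$ be opposite Borel subgroups, and put $\cB=G/B$. A \emph{decorated flag} is a point of $G/U$; the torus $T$ acts on the right. A generic pair of decorated flags has trivial stabilizer and a complete invariant $h(A,A')\in T$, with
\[
 h(As,A's')=h(A,A')\,s\,s'^*,\qquad h(A',A)=h(A,A')^*,
\]
the second identity up to a central constant. For an adjoint group, a \emph{pinning} of a generic pair of flags is a pair of decorations with $h=1$. It is determined by either decoration.

Let $\Conf_k^\times$ be the space of $G$-orbits of decorated flags at the vertices of a $k$-gon, generic along each side. Choosing a vertex of an oriented triangle $\tau$ and a reduced word for $w_0$ determines a seed. Let $L_\tau$ be the lattice with basis indexed by the vertices of this seed.

\begin{fact}[Polygons \cite{FG06,GS19,BFZ,IOS}]\label{fact:polygon}\mbox{}
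\begin{enumerate}
\item $\Conf_3^\times$ contains an open torus with character lattice $L_\tau$. Write $\wt_a:L_\tau\to\Lambda$ for the weight at a vertex $a$, and $\iota_{ab}(\mu)$ for the exponent of $\mu(h(A_a,A_b))$. The basis vectors have dominant weights. The frozen ones are the $\iota_{ab}(\varpi)$ with $\varpi$ fundamental.
\item The space of triples of flags for $H$, with a pinning on each side, contains an open torus with cocharacter lattice $L_\tau$. If $ab$ is a counterclockwise side, rescaling its pinning at $a$ by $\mu\in\Lambda$ is the action of $\iota_{ab}(\mu)$. At a vertex $a$, the decoration from the first side divided by that from the second, in counterclockwise order around $a$, is the homomorphism to $T_H$ given by $\wt_a$.
\item Gluing two triangles gives seeds for a quadrilateral. All these seeds of a triangle, or of a quadrilateral, are related by mutations. They are $\mathcal A$-mutations for $G$ and the Langlands dual $\mathcal X$-mutations for $H$. The smooth affine varieties $\Conf_3^\times$ and $\Conf_4^\times$ are the spectra of the upper cluster algebras, with frozen variables inverted.
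\item The torus in \textup{(i)} maps to the torus in \textup{(ii)} for $G_\ad$. The mutable coordinates $X_k$ pull back to the ratios of the two terms of the exchange relations.
\end{enumerate}
\end{fact}

The last assertion of (ii) is the usual formula for the diagonal part of the transport across a corner. It is read off from the reduced word at the chosen vertex, and holds at the other vertices by mutation invariance. We fix the orientation convention for cluster coordinates by (ii), for all adjoint groups at once.

\begin{fact}[Punctured surfaces \cite{GS18,GS19}]\label{fact:surface}
Let $\Sigma$ have genus $h$ and $n\ge2$ punctures, with $h+n\ge3$. Ideal triangulations without self-folded triangles are connected by flips, and give cluster Poisson coordinates $X_k$ on the space of framed local systems for an adjoint simple group. The quiver has no isolated vertex and admits a reddening sequence. The action of $W$ which changes the invariant flag at one puncture is by cluster transformations.
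\end{fact}

We will use the following consequence twice. The eigenvalues at the punctures are Casimir monomials, whereas no $X_k$ in any seed is a Casimir. So no $X_k$ is constant on a component of a subgroup cut out by eigenvalue monomials. Therefore
\begin{equation}\label{eq:restrict}
 \begin{gathered}
 \text{monomial degree functions on such a component}\\
 \text{transform by the tropical mutation rule.}
 \end{gathered}
\end{equation}
Tropicalization always replaces sums by maxima.

\begin{fact}[Theta functions {\cite{BFZ,GHKbir,GHKK}, \cite[App.~A]{Qin}}]\label{fact:theta}
Consider a seed of full rank, with frozen variables inverted. The tori of any seed and its neighbors cover the cluster variety up to codimension two, and their Laurent rings intersect in the upper cluster algebra. If there is a reddening sequence, this algebra has a basis $\vartheta_m$ indexed by the integral tropical points of the Langlands dual $\mathcal X$-variety. In every seed,
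\[
 \vartheta_m=x^mP_m(X),\qquad P_m(0)=1,
\]
where $m$ denotes the coordinate vector in that seed. The polynomial $P_m$ depends only on the mutable parts of $m$ and of the exchange matrix.
\end{fact}

\subsection{Log Calabi--Yau varieties}
The variety $\cM_G$ is irreducible and normal, and Goldman's form is symplectic on its smooth locus \cite{HSS}. It is the closed Poisson subvariety of the character variety of the once-punctured surface defined by trivial monodromy. Su's results therefore give the following.

\begin{fact}[{\cite[Thm.~11.1 and its proof, Props.~11.4--11.5, Lem.~11.6]{Su}}]\label{fact:su}
The variety $\cM_G$ has a normal projective compactification $(\overline\cM,D)$ whose reduced boundary supports an effective ample Cartier divisor. Suppose a nonzero top form is regular on a resolution of $\cM_G$ and has at most simple poles along all divisors at infinity. Then this form is a constant multiple of $\Omega$, its divisor on $\overline\cM$ is $-D$, and $(\overline\cM,D)$ is log canonical.
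\end{fact}

\begin{fact}[{\cite[Thm.~1.1]{BL}}]\label{fact:bl}
Let $(\overline\cM,D)$ be a projective log canonical pair with $K_{\overline\cM}+D\sim0$, where $D$ is the support of an effective ample Cartier divisor. Then $\C[\overline\cM\setminus D]$ has a basis which is valuatively independent for all valuations of log discrepancy zero.
\end{fact}

The logarithmic volume form of a torus has at most a simple pole along any divisor, and has a pole exactly along toric divisors. In a finite extension of function fields, $\ord_E(\Omega)+1$ is multiplied by the ramification index.

\section{Charts from cutting the surface}\label{sec:charts}

Throughout, $\Gamma$ is either one oriented nonseparating simple closed curve or a disjoint pair of such curves with connected complement. Put $\Sigma=S\setminus\Gamma$. Each $\gamma\in\Gamma$ gives two punctures $\gamma_\pm$, labeled so that $\gamma$ runs counterclockwise around $\gamma_+$. Let $P$ be the set of punctures. Fact~\ref{fact:surface} applies to $\Sigma$, and a triangulation of $\Sigma$ has $4g-4$ triangles.

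\subsection{Framed local systems on the cut surface}
Let $Y=\Hom(\pi_1\Sigma,G)\simeq G^{2g-1}$, with counterclockwise monodromies $M_p$ for $p\in P$. Put $\tG=\{(M,B')\in G\times\cB:MB'=B'\}$. The \emph{eigenvalue} $t\in T$ of such a pair is defined by $MA=At$, for a decoration $A$ of $B'$. Set
\[
 \tY=Y\times_{G^P}\tG^P,\qquad Z=\{t_{\gamma_-}=t_{\gamma_+}^*\text{ for all }\gamma\in\Gamma\}\subset\tY,\qquad t_\gamma=t_{\gamma_+}.
\]
Let $\hY\to\tY$ be the $T^P$-torsor of decorations. Functions on $\hY$ of weight $\lambda\in\Lambda^P$ are the sections of a line bundle $\cO(\lambda)$.

\begin{lemma}\label{lem:dimension}
The schemes $\tY$ and $Z$ are integral local complete intersections, of dimensions $\dim Y$ and $\dim Y-r|\Gamma|$. For each $p$, the locus in $\tY$ where $M_p$ is not regular has codimension at least two.
\end{lemma}

\begin{proof}
We count points over $\mathbb F_q$; in this proof $G$ and $T$ denote the finite split groups. If $M_p$ is weighted by a class function $f_p$, Frobenius' formula gives the count
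\[
 |G|^{2g-1}\sum_{\chi\in\operatorname{Irr}G}\chi(1)^{2-2g}\prod_p\langle f_p,\chi\rangle .
\]
Put $R_\psi=\operatorname{Ind}_B^G\psi$ for a character $\psi$ of $T$. For $\tY$, every $f_p$ is $R_1$. For $Z$, Fourier inversion on $T$ replaces the two factors belonging to $\gamma$ by $|T|^{-1}\sum_\psi\langle R_\psi,\chi\rangle^2$. This last sum is bounded independently of $q$, and equals $1$ for $\chi=1$. Moreover $\sum_{\chi\ne1}\chi(1)^{-2}\to0$ as $q\to\infty$ \cite[Thm.~1.1]{LS}. By the Lang--Weil estimate, both schemes have the stated dimension and exactly one component of that dimension. Their defining equations allow no smaller component, so they are irreducible local complete intersections. The tori of Section~\ref{subsec:tori} give smooth open subsets, so they are reduced.

For the last assertion, replace one $f_p=R_1$ by its product with the indicator function of the nonregular elements. Because there is another puncture, only constituents of $R_1$ contribute. The trivial character contributes $O(q^{-2})$ to the sum, since the nonregular locus has codimension two in $\tG$. Each other constituent contributes $O(\chi(1)^{-2})=O(q^{-2})$.
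\end{proof}

Let $\cM_G^\Gamma$ parametrize a general representation $\rho$ together with a flag $B_+$ fixed by $\rho(\gamma)$, for each $\gamma\in\Gamma$. Let $B_-$ be the opposite fixed flag. Birationally, $\cM_G^\Gamma\to\cM_G$ is Galois with group $W^\Gamma$. Placing $B_\pm$ at $\gamma_\pm$ gives a point of $Z$. Conversely, a point of $Z$ with regular eigenvalues and decorations $A_\pm$ has a unique gluing along $\gamma$ such that
\begin{equation}\label{eq:glue}
 h(A_+,A_-)=1 .
\end{equation}
The decorations $(A_+s,A_-s^{*-1})$ give the same gluing. Thus $\cM_G^\Gamma$ is irreducible. Rescaling $A_+$ alone defines the twist action. Define $\cM_H^\Gamma$ in the same way.

\subsection{One lattice and two tori}\label{subsec:tori}
Coordinates of the following kind go back to Fock--Goncharov \cite{FG06} and Bonahon--Dreyer \cite{BD}. We need a normalization in which the coordinates for $G$ and $H$ are exactly dual.

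A \emph{chart} $c$ for $\Gamma$ consists of a triangulation of $\Sigma$ without self-folded triangles, a seed in each triangle, and base edges. To specify the last, lift $\gamma$ to the universal cover of $S$, and choose edges $e_\pm$ ending at the vertices $\gamma_\pm$ on its two sides. We call these two ends the \emph{base ends}. The \emph{sector} at $\gamma_\pm$ consists of the triangles between $e_\pm$ and $\gamma e_\pm$.

Write $[\mu]_p$ for the copy of $\mu\in\Lambda$ indexed by $p$. Let $\widetilde L_c$ be the quotient of $\bigoplus_\tau L_\tau\oplus\Lambda^P$ by the relations
\begin{equation}\label{eq:relations}
 \iota^\tau_{ab}(\mu)-\iota^{\tau'}_{ab}(\mu)=\epsilon_a[\mu]_a-\epsilon_b[\mu^*]_b .
\end{equation}
Here the edge $ab$ is counterclockwise in $\tau$ and clockwise in $\tau'$, and $\epsilon$ is $1$ at a base end and $0$ elsewhere. Summing over the corners at $p$ defines $\wt_p:\widetilde L_c\to\Lambda$. Identify $[\mu^*]_{\gamma_-}$ with $[\mu]_\gamma:=[\mu]_{\gamma_+}$, and define $L_c$ inside the resulting quotient by
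\[
 \wt_{\gamma_-}(m)=\wt_{\gamma_+}(m)^*\quad(\gamma\in\Gamma).
\]
Put $\lambda_\gamma=\wt_{\gamma_+}$, $\lambda=(\lambda_\gamma)_{\gamma\in\Gamma}$ and $\Delta=\prod_\gamma\prod_{\alpha>0}(\alpha(t_\gamma)-1)$.

\begin{proposition}\label{prop:tori}\mbox{}
\begin{enumerate}
\item $\cM_G^\Gamma$ is birational to the torus with character lattice $L_c$. The monomial $x^m$ has twist weight $\lambda(m)$, and $x^{[\mu]_\gamma}=\mu(t_\gamma)$. Moreover $\C[\cM_G]\subset\C[L_c][\Delta^{-1}]$.
\item $\cM_H^\Gamma$ is birational to the torus with cocharacter lattice $L_c$. The cocharacter $[\mu]_\gamma$ acts by regluing, and $t_\gamma^{-1}$ has degree $\lambda_\gamma(m)$ at $m$.
\item Two charts for $\Gamma$ are related by mutations and monomial changes. The mutations for $G$ and $H$ are Langlands dual, and the monomial changes induce the same maps of lattices.
\end{enumerate}
\end{proposition}

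\begin{proof}
(i) Decorate the sector at $\gamma_\pm$ by $A_\pm$, and extend equivariantly. The two values of $h$ on an edge agree, except for a factor $t_p$ at a base end. These are the relations \eqref{eq:relations}. So the locus in $\hY/G$ where every triangle lies in its torus is the torus with character lattice $\widetilde L_c$. Matching the eigenvalues and dividing by the ambiguity in \eqref{eq:glue} gives $L_c$. The gluing is regular where $\Delta\ne0$.

(ii) Choose a pinning on each edge of $\Sigma$. Let $A_\pm$ be the decorations at $\gamma_\pm$ given by the pinnings of $e_\pm$, and put
\[
 \zeta_\gamma=h(A_+,A_-)^{-1}\in T_H .
\]
The triangle coordinates and the $\zeta_\gamma$ determine the representation and its flags. Let $[\mu]_\gamma$ rescale $\zeta_\gamma$. By Fact~\ref{fact:polygon}(ii), changes of pinning give exactly \eqref{eq:relations}. The product of the corner ratios around $p$ is $t_p^{-1}$. Hence matching the eigenvalues cuts out a group with cocharacter lattice $L_c$. The torus in (i) for the simply connected cover of $H$ maps by an isogeny onto one component of this group. That component is birational to $\cM_H^\Gamma$.

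(iii) Changes of a triangle seed and flips of other edges than base edges are covered by Fact~\ref{fact:polygon}(iii). It remains to move a base end counterclockwise across a triangle $\tau$ at $p$. For $G$, the decoration of this corner is divided by $t_p$. For $H$, the coordinate $\zeta_\gamma$ is multiplied by the corner ratio, or by its image under $*$ if $p=\gamma_-$. In both cases $m$ changes to $m+[\wt(m_\tau)]_p$, the weight being taken at this corner.
\end{proof}

Reversing $\gamma$ and using $\gamma e_\pm$ as base edges gives the same two tori. By (iii) and \eqref{eq:restrict}, the integral monomial degree functions on $\cM_H^\Gamma$ form a set $\cL_\Gamma$ independent of the chart. Each chart identifies $\cL_\Gamma$ with $L_c$. The eigenvalues along the curves of $\Gamma$ are algebraically independent, so $\lambda:L_c\to\Lambda^\Gamma$ has finite cokernel.

\subsection{Orders}
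A linear form $u:L_c\to\R$ is \emph{negative} if it is injective and negative on the exponent of every $X_k$. The values $u(X_k)$ are tropical coordinates for $G_\ad$, and they can be prescribed subject only to the matching of eigenvalues. By Fact~\ref{fact:polygon}, $\alpha(t_\gamma)^{-1}$ is a nonconstant monomial in the $X_k$ with nonnegative exponents, for every positive root $\alpha$. Thus
\begin{equation}\label{eq:positive}
 u([\alpha]_\gamma)>0\qquad\text{for negative $u$ and }\alpha>0 .
\end{equation}
An \emph{order} on $c$ is a pair $(\xi,u)$, where $u$ is negative and $\xi:\Lambda^\Gamma\to\R$ is injective and positive on positive roots. It compares exponents first by $\xi\circ\lambda$ and then by $u$. Leading exponents extend multiplicatively to rational functions. Not every chart has an order; Lemma~\ref{lem:spin} supplies one that does, for every $\Gamma$.

\section{Spinning a triangulation}\label{sec:spin}

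Let $\gamma,\delta$ be disjoint with connected complement. In $S\setminus\gamma$, choose an annulus around $\delta$ each of whose boundary circles consists of two arcs joining $\gamma_+$ to $\gamma_-$. For $g=2$ the two circles are identified. For $g>2$, insert the remaining handles along one of these arcs. In the universal cover, let $a,a',\delta a$ be consecutive vertices on the right of $\delta$, and $b,b',\delta b$ consecutive vertices on its left. Arrange that $a,b'$ lie over $\gamma_+$ and $a',b$ over $\gamma_-$. Triangulate the annulus by two fans:
\[
 \text{first fan: }(b,a,a'),\ (b,a',\delta a);\qquad
 \text{second fan: }(\delta a,b,b'),\ (\delta a,b',\delta b).
\]
Extend this to a chart $c_0$ for $\gamma$ whose base edges do not cross $\delta$. Use one reduced word in half of the triangles, and its image under $*$ in the other half. Let $c_n$ be the image of $c_0$ under the Dehn twist which moves the left side by $\delta^{-n}$. We identify $L_{c_n}$ with $L_{c_0}$.

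Replacing the apex $b$ of the first fan by $\delta_+$, and the apex $\delta a$ of the second by $\delta_-$, gives a chart $c$ for $\gamma\cup\delta$. Its new base edges are $\delta_+a$ and $\delta_-b$. For $m\in L_{c_0}$, represented in the triangles, let $\nu_1$ and $\nu_2$ be the total weights of the two fans at their apexes. Define
\begin{equation}\label{eq:J}
 J(m)=m+\iota_{\delta_-,b}(\nu_1^*)+\iota_{\delta_+,\delta a}(\nu_2^*)\in L_c,
\end{equation}
the two new terms being placed in the second and in the first fan, respectively.

\begin{lemma}[Spinning]\label{lem:spin}
The map $J$ is an isomorphism preserving $\lambda_\gamma$. For $m\in L_c$ put $K_n(m)=J^{-1}(m+n[\lambda_\delta(m)]_\delta)$.
\begin{enumerate}
\item Suppose that $\lambda_\delta(m)$ is strictly dominant. For $n\gg0$, the degree function $m$ on $\cM_H^{\gamma\cup\delta}$ gives the coordinates of $c_n$ the degrees $K_n(m)$.
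\item There is a negative form $u$ on $L_c$ such that $u\circ J$ is negative on $L_{c_0}$, with the following property. For each $n$, the monomial degree function
\[
 u_n(m)=u(m)+n\,u([\lambda_\delta(m)]_\delta)=(u\circ J)(K_nm)
\]
on $\cM_G^{\gamma\cup\delta}$ restricts to the monomial degree function $u\circ J$ of the chart $c_n$.
\end{enumerate}
\end{lemma}

\begin{idea}
In both cases the apex of each fan is close to a flag fixed by $\rho(\delta)$. Replacing it by that flag is a monomial change of coordinates, and the change is $J$ for both groups.
\end{idea}

\begin{proof}
\emph{Step 1: the lattice map.} Formula \eqref{eq:J} sends the relation of the edge $b\,\delta a$ to zero. It sends the relation of $ba$ to $[\mu]_{\delta_+}-[\mu^*]_{\delta_-}=0$. It preserves the weights at $\gamma_\pm$, and gives the weights $\nu_1+\nu_2^*$ and $\nu_1^*+\nu_2$ at $\delta_+$ and $\delta_-$. So $J$ is well defined. Any $m\in L_c$ can be represented without a term $[\mu]_\delta$, and is then the image of $m-\iota_{\delta_-,b}(\lambda_\delta(m)^*)$. Since the ranks agree, $J$ is an isomorphism.

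\emph{Step 2: a limit formula.} Consider a sequence of points of the cover for $\gamma\cup\delta$, over a complete algebraically closed nonarchimedean field containing the trivially valued field $\C$. Say that it \emph{spins} if two conditions hold. First, after translation by group elements, the flags of the first fan converge to a configuration in its triangle tori, $B_+$ converges to the apex flag, and $B_-$ converges to a flag in general position with it. Second, after other translations, the same holds for the second fan, with $B_+$ and $B_-$ exchanged. Here $B_\pm$ are the flags of $\delta$. Write $\approx$ for equality up to a factor tending to a complex constant.

For $G$, normalize $A_\pm$ by \eqref{eq:glue}. Then $A_b\approx A_+h(A_-,A_b)^*$ in the first fan, and $A_{\delta a}\approx A_-h(A_+,A_{\delta a})^*$ in the second. Homogeneity gives
\begin{equation}\label{eq:limitG}
 x_{c_0}^m\approx x_c^{J(m)} .
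\end{equation}

For an adjoint group, choose pinnings for $c_0$, and let $m$ be the vector of degrees. Replace the apexes by $B_\pm$, keeping the decorations at the other ends of the edges. This does not change the degrees, far enough along the sequence. The pinnings must then be made equivariant under $\delta$. The pinning of $\delta_+\delta a$ came from $b\,\delta a$; we rescale it at $\delta a$ to the decoration from $\delta b\,\delta a$. The factor is the corner ratio of the second fan, of degree $\nu_2$. Likewise, we rescale the pinning of $\delta_-b$ at $b$ to the decoration from $ba$, by a factor of degree $\nu_1$. By Fact~\ref{fact:polygon}(ii), these changes add the two terms of \eqref{eq:J}. Finally, for the decorations $A_a,A_b$ from the pinning of $ba$,
\[
 1=h(A_b,A_a)\approx\frac{h(A_b,A_-)\,h(A_+,A_a)}{h(A_+,A_-)}=\zeta_\delta .
\]
Thus the degrees in the chart $c$ are $J(m)$.

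\emph{Step 3: proof of \textup{(i)}.} The degree of $t_\delta$ is strictly antidominant. Hence $\rho(\delta)^{-n}B_b\to B_+$ and $\rho(\delta)^nB_{\delta a}\to B_-$. So our point, viewed in the charts $c_n$, spins. Replacing the base edge at $\delta_-$ by its translate under $\delta^{-n}$ changes $m$ to $m+n[\lambda_\delta(m)]_\delta$. Step~2 now gives (i).

\emph{Step 4: a negative form on $c_0$.} Give the coordinates on each edge a common negative degree. Give the interior coordinates negative degrees, equal at corresponding vertices of all triangles. Let $d_\pm$ be the resulting degrees of the eigenvalues at $\gamma_\pm$. By the choice of reduced words, $d_++d_-$ is fixed by $*$. Hence so is the mismatch $d_+-d_-^*$. The edges $\delta a\,b'$ and $ba'$ are loops at $\gamma_+$ and $\gamma_-$. Lowering their degrees by suitable $*$-invariant amounts removes the mismatch. A small perturbation gives a negative form. The edges $ba$ and $b\,\delta a$ join $\gamma_-$ to $\gamma_+$, so their degrees do not affect the mismatch.

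\emph{Step 5: proof of \textup{(ii)}.} Take a point of $\cM_G^\gamma$ inducing a generic negative form. Move it by a cocharacter which sends the coordinates $X_k$ of $ba$ and $b\,\delta a$ to zero and fixes all other $X_k$. The two fans of flags stay fixed up to translation. The shear along either edge contracts each bounded part of a big cell toward the flag at one end of that edge. This end is on the same side of $\delta$ for both edges, and changes side when the direction of crossing is reversed.

The flags at the ends of every edge are in general position. Therefore one of $\rho(\delta)^{\pm1}$ maps a fixed polydisc around $B_b$, in the frame of the first fan, into smaller and smaller polydiscs around $B_b$. Let $B_+$ be its fixed flag. It tends to $B_b$ in this frame, and to $B_b$ or $B_{\delta b}$ in the frame of the second fan. The opposite direction gives a fixed flag $B_-$, which tends to $B_{\delta a}$ in the second frame and to $B_a$ or $B_{\delta a}$ in the first. So the sequence spins.

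Take a term far enough along the sequence. By \eqref{eq:limitG}, the degrees of the monomials of $c$ form an injective linear form $u$, and $u\circ J$ is negative. By injectivity, the induced degree function is monomial. Step~2 for $G_\ad$ shows that $u$ is negative: split the degree of each edge equally between its triangles, and note that $\nu_1,\nu_2$ are then antidominant. This proves (ii) for $n=0$. Applying the Dehn twist proves it for all $n$.
\end{proof}

\section{Top terms of regular functions}\label{sec:top}

\subsection{Theta functions on the cut surface}
The next proof follows the covering arguments of \cite{Shen,IOS}, with the eigenvalues $t_p$ as frozen variables.

\begin{lemma}\label{lem:upper}
Outside a subset of codimension two, $\hY$ is a $G$-torsor over a cluster variety of full rank, with lattice $\widetilde L_c$ and the quiver of Fact~\ref{fact:surface}. Hence $\C[\hY]^G$ has a basis $(\vartheta_m)_{m\in\widetilde L_c}$ as in Fact~\ref{fact:theta}, with $\vartheta_{m+[\mu]_p}=\mu(t_p)\vartheta_m$.
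\end{lemma}

\begin{proof}
The stack $[\tY/G]$ is the fiber product of the stacks $[\cB^3/G]$ of the triangles over the stacks $[\cB^2/G]$ of the edges. Stratify it by the relative positions along the edges, and let $d_e$ be the codimension of the position at $e$. For a triangle with codimensions $d_1\ge d_2\ge d_3$, the stratum in $\cB^3$ has codimension at least $d_1+d_2$. Each edge stratum is a classifying stack. Hence the stratum in $\tY$ has codimension at least
\[
 \sum_\tau(d_1+d_2)-\sum_ed_e=\tfrac12\sum_\tau(d_1+d_2-d_3).
\]
Suppose that two edges are nongeneric. If the nongeneric edges meet at least three triangles, this number is at least $3/2$. Otherwise they meet two triangles. These share exactly two edges, because $\Sigma$ has at least four triangles, and the number is at least $2$. So, up to codimension two, $\hY$ is covered by the open sets $U_e$ on which all edges other than $e$ are generic.

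Move the base ends off $e$. Then $U_e/G$ is a fiber of the map which records the mismatches of $h$ on the product of $T^P$, one copy of $\Conf_4^\times$ and copies of $\Conf_3^\times$. Rescaling the corner decorations and the $t_p$ acts transitively on the target of this map, and preserves the cluster tori. By Facts~\ref{fact:polygon}(iii) and~\ref{fact:theta}, the fiber is therefore covered up to codimension two by the initial torus and its neighbors at the vertices inside these polygons. Letting $e$ vary gives all neighbors.

The $X_k$ are algebraically independent on $\hY$, so the seed has full rank. In particular, any signs in the exchange relations can be removed by rescaling the variables. Since $\hY$ is Cohen--Macaulay, functions extend across codimension two. Facts~\ref{fact:surface} and~\ref{fact:theta} give the basis.
\end{proof}

For $m\in L_c$, the restriction of $\vartheta_m$ to $Z$ is a rational function on $\cM_G^\Gamma$ of twist weight $\lambda(m)$, again denoted $\vartheta_m$. By Proposition~\ref{prop:tori}(iii), it depends up to a scalar only on the point $m\in\cL_\Gamma$. In every chart and for every order, its leading exponent is the coordinate vector of $m$. In particular, these restrictions are linearly independent.

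\subsection{The Weyl group}
Let $s_{p,\alpha}$ be the reflection at $p$ in a simple root $\alpha$. Over regular elements one has $\tG=G\times_{T/W}T$. By Lemma~\ref{lem:dimension}, $s_{p,\alpha}$ is thus an automorphism of $\tY$ in codimension one, and it fixes the divisor $\alpha(t_p)=1$ pointwise. It moves the flag within a line of type $\alpha$. So it acts on $\cO(\lambda)$ when $\langle\lambda_p,\alpha^\vee\rangle=0$, trivially over that divisor.

\begin{lemma}\label{lem:weylG}
Let $\gamma\in\Gamma$, let $\alpha$ be simple, and let $s_\alpha$ be the corresponding deck transformation of $\cM_G^\Gamma$. On the hyperplane $\langle\lambda_\gamma(m),\alpha^\vee\rangle=0$ there is a continuous, homogeneous, piecewise linear function $k_\alpha$ such that, at lattice points,
\[
 s_\alpha^*\vartheta_m=\vartheta_{m-k_\alpha(m)[\alpha]_\gamma},\qquad k_\alpha(m)\in\Z,\qquad
 k_\alpha(m+[\mu]_\gamma)=k_\alpha(m)+\langle\mu,\alpha^\vee\rangle .
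\]
\end{lemma}

\begin{proof}
First consider $s=s_{p,\alpha}$ on $\tY$. By Fact~\ref{fact:surface}, there is a second seed with the same mutable exchange matrix such that $s^*X_k'=X_k$.

In any seed, the $G$-stable prime divisors outside the torus are those on which a mutable variable $x_k$ vanishes. In the neighboring torus, $x_k$ is $1+X_k$ times a unit. So $x_k$ vanishes to first order on such a divisor, and the other variables are units. These divisors are characterized by two conditions: $X_k=-1$ on them, and some $X_j$ has a zero or pole along them. Here we use that the $X_j$ are independent and that the quiver has no isolated vertex.

This characterization involves only the $X$-coordinates, so $s$ matches the divisors of the two seeds. Therefore $s^*$ carries a monomial of the second seed, with weight at $p$ orthogonal to $\alpha^\vee$, to a monomial of the first seed with the same mutable exponents. By Fact~\ref{fact:theta}, $s^*$ permutes the theta functions of these weights up to scalars, by a piecewise linear map.

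The difference $s^*\vartheta_m-\vartheta_m$ vanishes on the reduced divisor $\alpha(t_p)=1$, so it is divisible by $\alpha(t_p)-1$ in $\C[\hY]^G$. Multiplication by $\alpha(t_p)$ permutes the basis freely. Hence $s^*\vartheta_m$ is $\vartheta_m$ times an integral power of $\alpha(t_p)$.

On functions of twist weight orthogonal to $\alpha^\vee$, the deck transformation is $s_{\gamma_+,\alpha}s_{\gamma_-,\alpha^*}$. On $Z$ we have $\alpha^*(t_{\gamma_-})=\alpha(t_\gamma)$. This gives the first formula, and the last follows from $s_\alpha^*\mu(t_\gamma)=(s_\alpha\mu)(t_\gamma)$.
\end{proof}

Define
\begin{equation}\label{eq:chamber}
 C_\Gamma=\{m\in\cL_\Gamma:\ \lambda(m)\text{ is dominant, and }k_\alpha(m)\ge0\text{ whenever }\langle\lambda(m),\alpha^\vee\rangle=0\},
\end{equation}
where $\alpha$ runs over the simple roots of $G^\Gamma$. Let $\lambda=\lambda(m)$ be dominant. The coset $m+[\Lambda^\Gamma]$ contains a point where all the relevant $k_\alpha$ vanish. With this point as origin, $W_\lambda$ acts on the coset in the standard way. Thus every $W_\lambda$-orbit meets $C_\Gamma$ exactly once. For $m\in C_\Gamma$, let $\Theta_m$ be the sum of the theta functions in its orbit. By \eqref{eq:positive}, $\Theta_m$ has leading exponent $m$ for every order.

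\subsection{Restriction and lifting}
The following is a group analog of Broer's vanishing theorem \cite{Broer}.

\begin{lemma}\label{lem:vanishing}
Let $\lambda$ be dominant. Then $H^i(\tG,\cO(\lambda))=0$ for $i>0$. The image of $\C[G]\otimes H^0(\cB,\cO(\lambda))$ in $H^0(\tG,\cO(\lambda))$ is stable under $\C[T]^{W_\lambda}$, and generates the whole space over $\C[T]$.
\end{lemma}

\begin{proof}
Let $Q$ be the parabolic subgroup for which $\cO(\lambda)$ is ample on $G/Q$. Let $\tG_Q\subset G\times G/Q$ be the variety of pairs consisting of an element and a fixed point.

The map $G\times\cB\to\cB^2$, $(M,B')\mapsto(B',MB')$, is smooth. Let $D$ be the preimage of the complement of the open orbit. Its class is $2\rho$, the sum of the positive roots, so $K+D\sim0$. The Bott--Samelson resolution is crepant for the Schubert boundary \cite[\S2.2]{BK}. Hence $(G\times\cB,D)$ is log canonical, and the preimage of every proper orbit closure is a log canonical center. If $Q\ne G$, one of these centers has image $\tG_Q$. Ambro's vanishing theorem \cite[Thm.~4.4]{Ambro}, applied to $G\times\cB\to G\times G/Q$, gives $H^i(G\times G/Q,\mathcal I_{\tG_Q}(\lambda))=0$ for $i>0$. This is trivial for $Q=G$. So $\cO(\lambda)$ has no higher cohomology on $\tG_Q$, and its sections there form the image in the statement.

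Locally, $\tG\to\tG_Q$ is a smooth base change of the Grothendieck--Springer map of the Levi subgroup. The derived direct image of its structure sheaf is $\cO\otimes_{\C[T]^{W_\lambda}}\C[T]$, and $\C[T]$ is flat over $\C[T]^{W_\lambda}$. The assertions follow.
\end{proof}

\begin{proposition}\label{prop:top}
The ring $\C[\cM_G]$ has a basis $(F_m)_{m\in C_\Gamma}$ such that, in every chart for $\Gamma$ and for every order, the leading exponent of $F_m$ is the coordinate vector of $m$.
\end{proposition}

\begin{idea}
The twist components of a function can have poles where eigenvalues collide, but the top component cannot. This is seen by letting the gluing element go to infinity, as in the logarithmic double of \cite{Bal}. For a quantum description of cutting in type $A$, see \cite{SS}.
\end{idea}

\begin{proof}
Fix $\xi$ as in an order. For $0\ne f\in\C[\cM_G]$, write $f=\sum_\nu f_\nu$ by twist weights. The set of weights is $W^\Gamma$-stable. Hence the weight $\lambda$ maximizing $\xi$ is dominant, and $f_\lambda$ is $W_\lambda$-invariant. We regard $f_\nu$ as a rational section on $Z$ of the line bundle $\cO(\nu)$ with weights $\nu_\gamma,\nu_\gamma^*$ at $\gamma_+,\gamma_-$.

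\emph{Step 1: $f_\lambda$ is regular on $Z$.} We use notation for one curve; for two curves take the product of the constructions. A representation of $\pi_1S$ is a point of $Y$ with an element $y\in G$ conjugating $M=M_{\gamma_+}$ to $M'=M_{\gamma_-}^{-1}$. For $n_1,n_2\in U$, $\bar n_1,\bar n_2\in U^-$ and $s,\sigma\in T$, the formulas
\[
 y=n_1\sigma\bar n_1^{-1},\qquad
 M=\bar n_1(\sigma^{-1}\bar n_2\sigma)\,s\,n_2\bar n_1^{-1},\qquad
 M'=n_1\bar n_2\,s\,(\sigma n_2\sigma^{-1})n_1^{-1}
\]
satisfy $yMy^{-1}=M'$. The last two depend on $\sigma$ polynomially through $z_i=\alpha_i(\sigma)$. They cut out a scheme $\mathcal Z$ in the product of $Y$ with the space of parameters $(n_1,n_2,\bar n_1,\bar n_2,s,z)$.

The fiber $z=0$ is the open subset $Z^\circ\subset Z$ with flags $\bar n_1B$ and $n_1B^-$, and its $G$-translates cover $Z$. By Lemma~\ref{lem:dimension}, this fiber is integral and the $z_i$ form a regular sequence along it. Give $z_i$ the weight $\xi(\alpha_i)$. The associated graded ring of $\C[\mathcal Z]$ is then $\C[Z^\circ][z]$. We may assume that $f$ is homogeneous for central twists. Then $f$ is a character of $\sigma$ times a regular function on $\mathcal Z$, and its initial coefficient is regular on $Z^\circ$.

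To identify this coefficient, complete $\mathcal Z$ at the generic point of $Z^\circ$, where $s$ is regular. The two flags deform uniquely to fixed flags of $M$ and $M'$. They have decorations of the form
\[
 A_+=\bar n_1\sigma^{-1}\bar n\sigma U,\qquad A_-=n_1n\dot w_0U,
\]
with $\bar n\in U^-$ regular and $n\in U$ congruent to $1$ modulo $z$. Thus $h(yA_+,A_-)=\sigma(1+O(z))$. By \eqref{eq:glue}, the term $f_\nu$ becomes $\nu(\sigma)^{-1}(f_\nu|_{Z^\circ}+O(z))$. The initial coefficient of $f$ is therefore $f_\lambda$.

\emph{Step 2: sections on $Z$.} We have $Z=(Y\times T^\Gamma)\times_{(G\times T)^P}\tG^P$. This fiber product of smooth varieties has the expected dimension, so it is Tor-independent. Base change and Lemma~\ref{lem:vanishing} give
\[
 H^0(Z,\cO(\lambda))=\C[Y\times T^\Gamma]\otimes_{\C[(G\times T)^P]}\bigotimes_pH^0(\tG,\cO(\lambda_p)).
\]
Let $N$ be the image of $\C[Y]\otimes\bigotimes_pH^0(\cB,\cO(\lambda_p))$ in this space. It is fixed by $W_\lambda$, stable under $\C[T^\Gamma]^{W_\lambda}$, and generates the space over $\C[T^\Gamma]$. Averaging shows that $N$ is the space of $W_\lambda$-invariants. Also, every section extends to $\tY$. By Lemmas~\ref{lem:upper} and~\ref{lem:weylG}, $N^G$ has the basis $\Theta_m$, for $m\in C_\Gamma$ of weight $\lambda$.

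\emph{Step 3: lifting.} Lift $\Theta_m$ to a $G$-invariant family, parametrized by $Y$, of linear forms on $\bigotimes_\gamma V(\lambda_\gamma)\otimes V(\lambda_\gamma^*)$. Given a gluing, evaluate it on the identity tensors which the gluing defines. This is a regular function $F_m$ on $\cM_G$. Expand the identity tensors in eigenvectors of the $\rho(\gamma)$. The twist weights of $F_m$ are then weights of $\bigotimes_\gamma V(\lambda_\gamma)$, and by \eqref{eq:glue} the component of weight $\lambda$ is $\Theta_m$, up to a constant. So $F_m$ has leading exponent $m$ for every order, and the $F_m$ are linearly independent. They span by Steps~1 and~2 and induction on $\xi(\lambda)$.
\end{proof}

\section{The volume form and tropical points}\label{sec:volume}

\begin{proposition}\label{prop:volume}
For $G$ and for $H$, the form $\Omega$ pulls back in every chart to a constant multiple of the logarithmic volume form of the torus. The pair $(\overline\cM,D)$ of Fact~\ref{fact:su} is log canonical, with $K_{\overline\cM}+D\sim0$.
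\end{proposition}

\begin{proof}
Up to sign, the logarithmic form $\eta$ on $\cM_G^\Gamma$ is independent of the chart. We use a chart with an order.

\emph{The form descends.} Let $\eta_0=\bigwedge_kd\log X_k$, before the eigenvalues are matched. The cluster transformation $s_{p,\alpha}$ preserves $\eta_0$ up to sign. The sign is $-1$, since this nontrivial involution fixes pointwise a divisor on which $\eta_0$ is regular and nonzero. Hence $s_{\gamma_+,\alpha}s_{\gamma_-,\alpha^*}$ preserves $\eta_0$. Up to a constant, $\eta$ is obtained from $\eta_0$ by dividing by the invariant form of the torus of eigenvalue mismatches and multiplying by that of the twist torus. The deck transformation $s_\alpha$ changes the sign of each of these two forms. So $\eta$ is $W^\Gamma$-invariant and descends to $\cM_G$.

\emph{It has no poles over $\cM_G$.} All poles of $\eta$ are simple and come from toric divisors. We must therefore show that every nonzero integral monomial degree function $v$ is positive on some regular function. The group $W^\Gamma$ permutes these degree functions, since it preserves $\eta$. We may thus assume that $v([\alpha]_\gamma)\ge0$ for all $\alpha>0$ and all $\gamma$. Then $v(\Delta)$ is the value of $v$ on the leading exponent of $\Delta$. Since $\Delta^jF_m$ is a Laurent polynomial for large $j$, we get $v(F_m)\ge v(m)$.

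Suppose that $v(F_m)\le0$ for all $m$. The set $C_\Gamma$ contains all points of strictly dominant weight, so $v$ vanishes on $\ker\lambda$. Thus $v=\xi'\circ\lambda$ with $\xi'\ne0$. For $\lambda(m)$ strictly dominant, $v(F_m)\ge\max_w\xi'(w\lambda(m))>0$, a contradiction.

Fact~\ref{fact:su} now gives the assertions for $G$. For $H$, apply them to its simply connected cover, and use the isogeny in the proof of Proposition~\ref{prop:tori}(ii).
\end{proof}

\begin{lemma}\label{lem:tropical}
Restriction gives a bijection $\cL_\Gamma/W^\Gamma\simeq\cM_H(\Z^t)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:volume}, points of $\cL_\Gamma$ restrict to points of $\cM_H(\Z^t)$. Conversely, the extensions of $p\in\cM_H(\Z^t)$ form one orbit of rational monomial degree functions $m$. It remains to show that $m$ is unramified over $p$, and hence integral. An element $w$ of the inertia group fixes $\lambda(m)$. It also fixes the residues of the characters of the eigenvalue torus $T_H^\Gamma$ orthogonal to $\lambda(m)$. These characters are distinct monomials of degree zero, so their residues are distinct. Hence $w$ fixes these characters, and $w=1$.
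\end{proof}

The deck group acts on real monomial degree functions by continuous homogeneous piecewise linear maps, since the coordinates of the image are degrees of rational functions. The restriction $\pi:\cL_{\gamma\cup\delta}\to\cL_\gamma$ has the same properties.

\begin{lemma}\label{lem:weylH}
On the hyperplane $\langle\lambda_\gamma(m),\alpha^\vee\rangle=0$, the deck transformation $s_\alpha$ of $\cM_H^\gamma$ acts by $m\mapsto m-k'_\alpha(m)[\alpha]_\gamma$. The function $k_\alpha'$ is continuous and homogeneous, and $k'_\alpha(m+[\mu]_\gamma)=k'_\alpha(m)+\langle\mu,\alpha^\vee\rangle$.
\end{lemma}

\begin{proof}
The cluster transformation $s_{p,\alpha}$ for $H$ fixes pointwise a component of the divisor $\alpha^\vee(t_p)=1$, by the remarks before Lemma~\ref{lem:weylG} for the simply connected cover of $H$. By \eqref{eq:restrict}, its tropicalization is the identity on the corresponding hyperplane. Apply this at $\gamma_+$ and $\gamma_-$, and use \eqref{eq:restrict} for the locus of matching eigenvalues. We find that $s_\alpha$ does not change the degrees of the $X_k$. Thus $s_\alpha m=m+[\nu]_\gamma$ with $\nu\in\Lambda_\R$. Regluing is $W$-equivariant, so $s_\alpha(m+[\mu]_\gamma)=s_\alpha m+[s_\alpha\mu]_\gamma$. The identity $s_\alpha^2=1$ now gives $s_\alpha\nu=-\nu$, and the assertions follow.
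\end{proof}

\section{The duality}\label{sec:proof}

By Proposition~\ref{prop:volume} and Fact~\ref{fact:bl}, $\C[\cM_G]$ has a valuatively independent basis $\mathbf B$. Fix any such basis. By continuity, it is independent for all real monomial degree functions, and hence for all orders. In particular, its elements have distinct leading exponents for each order.

Suppose that $\theta\in\mathbf B$ has leading exponent $m$ for one order on a chart for $\Gamma$. Then $m\in C_\Gamma$, the element $\theta$ occurs in the expansion of $F_m$, and $F_m$ occurs in the expansion of $\theta$. So $\theta$ and $F_m$ have the same leading exponent for every order on every chart for $\Gamma$. We obtain a bijection
\[
 e_\Gamma:\mathbf B\xrightarrow{\ \sim\ }C_\Gamma\subset\cL_\Gamma .
\]
Let $\Phi_\Gamma(\theta)\in\cM_H(\Z^t)$ be the restriction of $e_\Gamma(\theta)$.

\subsection{Independence of the curve}

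\begin{proposition}\label{prop:independent}
The map $\Phi=\Phi_\Gamma$ does not depend on $\Gamma$.
\end{proposition}

\begin{proof}
Any two nonseparating curves are joined by a sequence in which consecutive curves are disjoint with connected complement \cite{Harer}. It therefore suffices to prove $e_\gamma=\pi\circ e_{\gamma\cup\delta}$. We use the notation of Lemma~\ref{lem:spin}.

Let $\theta\in\mathbf B$ and $m=e_{\gamma\cup\delta}(\theta)\in L_c$. Let $\theta^\gamma$ be the top component of $\theta$ for the twist along $\gamma$. Taking the $\gamma$-part of $\xi$ large shows that $\theta^\gamma$ still has leading exponent $m$. By \eqref{eq:positive}, $\mu\mapsto u([\mu]_\delta)$ is positive on positive roots. Hence
\begin{equation}\label{eq:stable}
 u_n(\theta^\gamma)=u_n(m)\qquad\text{for }n\gg0 .
\end{equation}
By Lemma~\ref{lem:spin}(ii), this equality says that $e_\gamma(\theta)$ has coordinates $K_n(m)$ in $c_n$. If $\lambda_\delta(m)$ is strictly dominant, Lemma~\ref{lem:spin}(i) gives $e_\gamma(\theta)=\pi(m)$.

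In general, choose $\theta'\in\mathbf B$ whose exponent $m'$ has $\lambda_\delta(m')$ strictly dominant. Fix $n$ such that \eqref{eq:stable} holds for both $\theta$ and $\theta'$. Let $\theta_N\in\mathbf B$ have exponent $Nm+m'$. It occurs in $\theta^N\theta'$ and has the same top weight along $\gamma$. Valuative independence gives
\[
 u_n(\theta_N^\gamma)\le u_n(Nm+m').
\]
The reverse inequality also holds. Indeed, $\Delta^j\theta_N^\gamma$ is a Laurent polynomial for large $j$, and $\Delta$ has the same leading exponent for $u_n$ as for every order. So $e_\gamma(\theta_N)$ has coordinates $K_n(Nm+m')$ in $c_n$, with $n$ independent of $N$. By the first case, $e_\gamma(\theta_N)=\pi(Nm+m')$. Divide by $N$ and let $N\to\infty$. Since $\pi$ is continuous, $\pi(m)$ has coordinates $K_n(m)$, and so equals $e_\gamma(\theta)$.
\end{proof}

\subsection{The walls}

\begin{proposition}\label{prop:bijective}
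The map $\Phi:\mathbf B\to\cM_H(\Z^t)$ is bijective.
\end{proposition}

\begin{proof}
Choose $\gamma$ and $\delta$ as above. Call a tropical point \emph{$\delta$-regular} if its length along $\delta$ is strictly dominant. Such a point has exactly one lift to $\cL_\delta$ of dominant weight, and this lift belongs to $C_\delta$. So it has exactly one preimage under $\Phi$. By Proposition~\ref{prop:independent},
\begin{equation}\label{eq:once}
 \text{every $\delta$-regular $W$-orbit in $\cL_\gamma$ meets $C_\gamma$ exactly once.}
\end{equation}

We claim that $k_\alpha=k'_\alpha$ on the facet where $\lambda_\gamma$ is dominant and orthogonal to $\alpha^\vee$. Let $m$ be a $\delta$-regular lattice point in the relative interior of this facet. The whole coset $m+[\Lambda]_\gamma$ is $\delta$-regular, since regluing along $\gamma$ preserves the eigenvalues along $\delta$. The difference $d=k'_\alpha-k_\alpha$ is constant on the coset. The reflection of Lemma~\ref{lem:weylH} sends a point with $k_\alpha=j$ to a point with $k_\alpha=-j-2d$. By \eqref{eq:once}, each of its orbits contains exactly one point with $k_\alpha\ge0$. Taking $j=0$ and $j=-1$ gives $0\le d\le\frac12$. The same holds for every positive multiple of $m$, so $d=0$ by homogeneity.

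The rays through such points are dense in the facet. To see this, lift a rational point along $\pi$, and perturb $\lambda_\delta$ while keeping $\lambda_\gamma$ fixed. This is possible because $(\lambda_\gamma,\lambda_\delta)$ has finite cokernel. The claim follows by continuity.

For every dominant $\lambda$, the action of $W_\lambda$ on tropical points of weight $\lambda$ is therefore its action on theta functions. Hence every $W$-orbit in $\cL_\gamma$ meets $C_\gamma$ exactly once. Lemma~\ref{lem:tropical} completes the proof.
\end{proof}

\subsection{Proofs of the main theorems}
Put $\theta_p=\Phi^{-1}(p)$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Part (i) is Lemma~\ref{lem:tropical}, and (ii) follows from the definition of $\Phi$ and Proposition~\ref{prop:independent}. For every admissible $\xi$, the top twist weight of $\theta_p$ is $\lambda_\gamma(e_\gamma(\theta_p))$. This equals $\ell_\gamma(p)$ by Proposition~\ref{prop:tori}(ii). The set of twist weights is $W$-stable, which gives (iii).

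For (iv), the character of $V(\mu)$ evaluated at $\rho(\gamma)$ has leading exponent $[\mu]_\gamma$, so $\theta_p$ occurs in it. Hence $v(\theta_p)\le0$ for every monomial degree function $v$ vanishing on $[\Lambda]_\gamma$. The exponents of $\Delta^j\theta_p$ therefore lie in the primitive sublattice $[\Lambda]_\gamma$. So $\theta_p$ is a $W$-invariant rational function of $t_\gamma$. It is regular because $\cM_G\to T/W$ is surjective, and its leading exponent is $[\mu]_\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The bijection is Proposition~\ref{prop:bijective}. If $(\theta'_p)$ is a second valuatively independent basis, then $\theta_p$ and $\theta'_p$ have the same leading exponent. Each occurs in the expansion of the other, so $v(\theta_p)=v(\theta'_p)$ for all $v$. These values determine the leading exponent, and hence $p$. A mapping class $\varphi$ preserves $\Omega$, and carries charts and orders for $\gamma$ to those for $\varphi(\gamma)$. It therefore carries $\theta_p$ to the element of index $\varphi\cdot p$ in another valuatively independent basis. This proves (i).

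For (ii), let $V_p$ be the space of functions $f$ with $v(f)\le v(\theta_p)$ for all $v\in\cM_G(\Z^t)$. It is finite dimensional, because these inequalities bound the poles along $D$. It is spanned by a subset of the basis. The elements for which some inequality is strict form the hyperplane $V_p'$ spanned by the basis elements in $V_p$ other than $\theta_p$. By (i), the mapping class group permutes the pairs $V'_p\subset V_p$.

The character variety of a maximal compact subgroup of $G$ is Zariski dense in $\cM_G$. Its Goldman measure is finite and invariant, so it defines an invariant Hermitian inner product on $\C[\cM_G]$. Replace $\theta_p$ by its component orthogonal to $V'_p$. This triangular change preserves valuative independence and leading exponents, and the resulting lines are permuted equivariantly.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ambro} F.~Ambro, \emph{Quasi-log varieties}, Proc. Steklov Inst. Math. 240 (2003).
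\bibitem{AB} H.~Arg\"uz and P.~Bousseau, \emph{Log Calabi--Yau compactifications of $SL(2,\C)$ character varieties}, arXiv:2608.10918.
\bibitem{Bal} A.~B\u{a}libanu, \emph{Steinberg slices and group-valued moment maps}, Adv. Math. 402 (2022).
\bibitem{BFZ} A.~Berenstein, S.~Fomin and A.~Zelevinsky, \emph{Cluster algebras III: Upper bounds and double Bruhat cells}, Duke Math. J. 126 (2005).
\bibitem{BL} H.~Blum and Y.~Liu, \emph{Valuative independence for Calabi--Yau varieties}, arXiv:2604.27890.
\bibitem{BD} F.~Bonahon and G.~Dreyer, \emph{Parameterizing Hitchin components}, Duke Math. J. 163 (2014).
\bibitem{BK} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.
\bibitem{Broer} B.~Broer, \emph{Line bundles on the cotangent bundle of the flag variety}, Invent. Math. 113 (1993).
\bibitem{CMMM} M.-W.~Cheung, T.~Magee, T.~Mandel and G.~Muller, \emph{Valuative independence and cluster theta reciprocity}, preprint, 2025.
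\bibitem{DS} D.~C.~Douglas and Z.~Sun, \emph{Tropical Fock--Goncharov coordinates for $\mathrm{SL}_3$-webs on surfaces I, II}, arXiv:2011.01768, arXiv:2012.14202.
\bibitem{FG06} V.~Fock and A.~Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).
\bibitem{FG09} V.~Fock and A.~Goncharov, \emph{Cluster ensembles, quantization and the dilogarithm}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{GS15} A.~Goncharov and L.~Shen, \emph{Geometry of canonical bases and mirror symmetry}, Invent. Math. 202 (2015).
\bibitem{GS18} A.~Goncharov and L.~Shen, \emph{Donaldson--Thomas transformations of moduli spaces of $G$-local systems}, Adv. Math. 327 (2018).
\bibitem{GS19} A.~Goncharov and L.~Shen, \emph{Quantum geometry of moduli spaces of local systems and representation theory}, arXiv:1904.10491.
\bibitem{GHK} M.~Gross, P.~Hacking and S.~Keel, \emph{Mirror symmetry for log Calabi--Yau surfaces I}, Publ. Math. IH\'ES 122 (2015).
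\bibitem{GHKbir} M.~Gross, P.~Hacking and S.~Keel, \emph{Birational geometry of cluster algebras}, Algebr. Geom. 2 (2015).
\bibitem{GHKK} M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).
\bibitem{Harer} J.~Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985).
\bibitem{HT} T.~Hausel and M.~Thaddeus, \emph{Mirror symmetry, Langlands duality, and the Hitchin system}, Invent. Math. 153 (2003).
\bibitem{HSS} H.-C.~Herbig, G.~W.~Schwarz and C.~Seaton, \emph{When does the zero fiber of the moment map have rational singularities?}, Geom. Topol. 28 (2024).
\bibitem{IOS} T.~Ishibashi, H.~Oya and L.~Shen, \emph{$\mathcal A=\mathcal U$ for cluster algebras from moduli spaces of $G$-local systems}, arXiv:2202.03168.
\bibitem{LS} M.~W.~Liebeck and A.~Shalev, \emph{Character degrees and random walks in finite groups of Lie type}, Proc. London Math. Soc. 90 (2005).
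\bibitem{MS} J.~March\'e and C.-L.~Simon, \emph{Valuations on the character variety: Newton polytopes and residual Poisson bracket}, Geom. Topol. 28 (2024).
\bibitem{PS} J.~H.~Przytycki and A.~S.~Sikora, \emph{On skein algebras and $\mathrm{SL}_2(\C)$-character varieties}, Topology 39 (2000).
\bibitem{Qin} F.~Qin, \emph{Bases for upper cluster algebras and tropical points}, J. Eur. Math. Soc. 26 (2024).
\bibitem{SS} G.~Schrader and A.~Shapiro, \emph{The algebraic modular functor conjecture in type $A_n$ quantum Teichm\"uller theory}, arXiv:2509.03820.
\bibitem{Shen} L.~Shen, \emph{Duals of semisimple Poisson--Lie groups and cluster theory of moduli spaces of $G$-local systems}, Int. Math. Res. Not. (2022).
\bibitem{Su} T.~Su, \emph{Log Calabi--Yau compactifications of relative character varieties}, arXiv:2611.39056.
\bibitem{SW} Z.~Sun and Z.~Wang, \emph{Coordinates for $\mathrm{SL}_3$-web basis elements in closed surfaces}, arXiv:2602.19445.
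\end{thebibliography}
\end{document}
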